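\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\dist}{\operatorname{dist}}

\title{Diffusion Limits for the Standard Map \\ up to the Time Scale of Scattering on Resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Chirikov standard map
\[
p_{n+1}=p_n+L\sin x_n,\qquad x_{n+1}=x_n+p_{n+1},
\]
when the parameter $L$ and the number of iterates $N$ tend to infinity together. We prove that the momentum, and more generally the Birkhoff sums of any mean zero H\"older observable, converge after rescaling to Brownian motion whenever $N=O(L^2)$. No parameters are excluded. A central limit theorem was previously known for $N=o(L^{1/4})$.

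As a consequence, the slow-fast standard map of Blumenthal, De Simoi and Zhang has a diffusion limit for every exponent $\alpha\ge1$, in place of $\alpha>8$. This includes the value $\alpha=1$ that arises from scattering on resonances.
\end{abstract}

\section{Introduction}

The standard map~\cite{Chirikov} is the area-preserving map of the cylinder given by
\[
p_{n+1}=p_n+L\sin x_n,\qquad x_{n+1}=x_n+p_{n+1}\bmod 2\pi .
\]
For large $L$, the random phase approximation treats the angles $x_n$ as independent and uniformly distributed. It predicts that the momentum diffuses with variance $L^2/2$ per step to leading order~\cite{Chirikov,RechesterWhite}. The prediction is hard to justify because hyperbolicity is lost in two \emph{critical strips} of width of order $1/L$ around $x=\pm\pi/2$. Indeed, elliptic islands exist for many arbitrarily large values of $L$~\cite{Duarte}.

It is therefore natural to let $L$ grow with the number of iterates $N$. Blumenthal, De Simoi \& Zhang~\cite{BDZ} formulated this problem in terms of the slow-fast system
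\begin{equation}\label{eq-slowfast}
\begin{aligned}
\varphi_{n+1}&=\varphi_n+\eps^{-\alpha}\sin2\pi\varphi_n+\eps^{-1-\alpha}\zeta_n \bmod 1,\\
\zeta_{n+1}&=\zeta_n+\eps\sin2\pi\varphi_n .
\end{aligned}
\end{equation}
This is the standard map with $L=2\pi\eps^{-\alpha}$, and the diffusive time for $\zeta$ is $N=\eps^{-2}$. The motivating case is $\alpha=1$, which models repeated scattering of a slow variable on a resonance; see~\cite{Dolgopyat,Neishtadt} for background. It corresponds to $N$ of order $L^2$. Using standard pairs, they proved a central limit theorem for $N=o(L^{1/4})$, and hence for $\alpha>8$. To our knowledge, this is the best previous result. Related work concerns compositions of standard maps with increasing parameters~\cite{Blumenthal} and standard maps with small random perturbations~\cite{BXY17,BXY18}.

In this paper we prove the weak invariance principle in the whole range $N=O(L^2)$, and hence obtain the diffusion limit for~\eqref{eq-slowfast} for all $\alpha\ge1$. Two thresholds have to be crossed. Beyond times of order $L$, it is no longer possible to discard the orbits that enter the critical strips. At times of order $L^2$, it is no longer possible to discard the orbits that enter them twice in succession, and these orbits come close to the largest islands.

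Our starting point is an idea of Korepanov, Kosloff \& Melbourne~\cite{KKM17}, developed further in~\cite{KKM18}. When the parameter of a family is tied to the time horizon, smooth dependence on the parameter is not required. It is enough to have a martingale-coboundary decomposition, in the sense of Gordin~\cite{Gordin}, with constants that are uniform over the family, together with convergence of the averaged quantities. In~\cite{KKM17} the uniformity comes from inducing schemes, which are not at our disposal here. We show that after adding noise of size $L^{-b}$, with $b$ arbitrarily large, the standard maps admit a uniform decomposition up to an error of order $L^{-4/3}$ in mean.

The noise is then removed by a shadowing map whose Jacobian is close to one. For this we need a polynomial bound on the inverse of the linearised equation along a typical deterministic orbit of length $N$. The bound is the main technical step. Isolated visits to the critical strips are handled by transversality, and consecutive visits by rescaling to conservative H\'enon maps.

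Our results are restricted to $N=O(L^2)$. We make no claim about longer times or about the limit $N\to\infty$ with $L$ fixed, and we do not obtain a rate of convergence.

\vspace{1ex}
The paper has the following structure. In Section~\ref{sec-main}, we state the main result, Theorem~\ref{thm-main}, and reduce it to one statement about the noisy system and one about the linearised equation. Section~\ref{sec-arcs} contains elementary estimates for unstable arcs. The noisy system is treated in Section~\ref{sec-noise} and the linearised equation in Section~\ref{sec-inv}. Applications, including~\eqref{eq-slowfast}, are given in Section~\ref{sec-eg}. A lemma on H\'enon maps is proved in Appendix~\ref{sec-Henon}.

\section{Invariance principle for families of standard maps}
\label{sec-main}

Let $\T=\R/2\pi\Z$ and set
\[
f(x)=2x+L\sin x,\qquad V(x)=f'(x)=2+L\cos x .
\]
Eliminating the momentum, the standard map becomes the recurrence
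\begin{equation}\label{eq-rec}
x_{n+1}+x_{n-1}=f(x_n),\qquad x_n\in\T .
\end{equation}
Thus $(x_n,x_{n+1})=T^n(x_0,x_1)$, where $T=T_L:\T^2\to\T^2$ is given by $T(x,y)=(y,f(y)-x)$. We identify a point $(x_0,x_1)$ with its orbit and write $V_n=V(x_n)$. Normalised Lebesgue measure $\mu$ on $\T^2$ is preserved by $T$ and by the time reversal $(x_n)\mapsto(x_{-n})$.

Let $v:\T^2\to\R$ be H\"older with $\int v\,d\mu=0$. Define $W=W_{L,N}\in C[0,1]$ by
\[
W(k/N)=N^{-1/2}\sum_{n=0}^{k-1}v(x_n,x_{n+1}),\qquad 0\le k\le N,
\]
and linear interpolation. Let $U_0,U_1,\dots$ be independent and uniform on $\T$, and set
\[
\sigma^2=\E\,v(U_0,U_1)^2+2\,\E\,v(U_0,U_1)v(U_1,U_2).
\]
Let $B$ denote standard Brownian motion.

\paragraph{Standing assumptions}
All limits are taken along an arbitrary sequence of pairs $(L,N)$ such that
\begin{equation}\label{eq-range}
L\to\infty,\qquad N\to\infty,\qquad N\le AL^2,
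\end{equation}
where $A>0$ is fixed. We always suppose that $L$ is sufficiently large. The letters $C,c$ denote positive constants that are independent of $L$, $N$ and the realisation of the noise introduced below. We write $|\cdot|_p$ for the norm in $L^p$, and $|E|$ for the Lebesgue measure of a subset $E$ of $\R$ or $\T$. Note that
\begin{equation}\label{eq-strip}
|\{x\in\T:|V(x)|\le r\}|\le Cr/L\quad\text{for all $r\ge1$}.
\end{equation}

\begin{thm}\label{thm-main}
Let $(x_0,x_1)$ be distributed according to a fixed absolutely continuous probability measure on $\T^2$. Under condition~\eqref{eq-range}, $W$ converges in distribution to $\sigma B$ in $C[0,1]$.
\end{thm}

\begin{rmk}\label{rmk-time}
Since $A$ is arbitrary, the same convergence holds on every bounded time interval. If $v$ depends on only one of the two coordinates, then $\sigma^2=\int v^2\,d\mu$.
\end{rmk}

The two ingredients of the proof are stated in Subsections~\ref{sec-Jacobi} and~\ref{sec-random}. They are combined in Subsection~\ref{sec-remove}.

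\subsection{The Jacobi matrix}\label{sec-Jacobi}

Linearising~\eqref{eq-rec} with fixed endpoints gives the symmetric $N\times N$ matrix $H=H(x)$,
\[
(H\psi)_n=V_n\psi_n-\psi_{n-1}-\psi_{n+1},\qquad 1\le n\le N,\quad \psi_0=\psi_{N+1}=0 .
\]
We equip $\R^N$ with the maximum norm and let $\|\cdot\|$ denote the corresponding operator norm. If $H$ is singular, we set $\|H^{-1}\|=\infty$. The derivatives $\partial x_{n+1}/\partial x_1$ and the leading principal minors of $H$ satisfy the same recurrence with the same initial values, so
\begin{equation}\label{eq-det}
\partial x_{N+1}/\partial x_1=\det H\qquad\text{($x_0$ fixed)}.
\end{equation}
For twist maps, a uniform bound on the inverse of this operator along infinite orbits is equivalent to uniform hyperbolicity~\cite{AMB}. A polynomial bound with high probability suffices for our purposes.

\begin{thm}\label{thm-inv}
Under condition~\eqref{eq-range}, $\mu(\|H^{-1}\|\ge L^2)\to0$.
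\end{thm}

This is proved in Section~\ref{sec-inv}.

\subsection{Random perturbations}\label{sec-random}

Given real numbers $\omega=(\omega_1,\omega_2,\dots)$, the \emph{$\omega$-orbit} of $(y_0,y_1)\in\T^2$ is defined by
\begin{equation}\label{eq-noisy}
y_{n+1}+y_{n-1}=f(y_n)+\omega_n,\qquad n\ge1 .
\end{equation}
Write $Z_n=(y_n,y_{n+1})$. For each fixed $\omega$, the maps $Z_0\mapsto Z_n$ preserve $\mu$, and~\eqref{eq-det} holds with $y$ in place of $x$.

Fix $b\ge1$ and set $\delta=L^{-b}$. Let $Z_0,\omega_1,\omega_2,\dots$ be independent, with $Z_0$ distributed according to $\mu$ and each $\omega_n$ uniform on $[-\delta,\delta]$. Then $Z_n$ is a stationary Markov chain. Define $\widetilde W$ in the same way as $W$, using $y_n$ instead of $x_n$.

\begin{thm}\label{thm-noise}
Let $g:\T^2\to\R$ be bounded and measurable, and let $\Psi:C[0,1]\to\R$ be bounded and Lipschitz. Under condition~\eqref{eq-range}, for every fixed $b\ge1$,
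\[
\E\,g(Z_0)\Psi(\widetilde W)\to\int g\,d\mu\;\E\,\Psi(\sigma B).
\]
\end{thm}

This is proved in Section~\ref{sec-noise}.

\subsection{Removing the noise}\label{sec-remove}

Part~(a) of the next lemma is a finite time shadowing statement of a familiar kind; compare~\cite{SauerYorke}. Part~(b) is what allows distributions to be compared.

\begin{lemma}\label{lem-shadow}
Let $M>0$ and let $G\subset\T^2$ be the open set where $\|H^{-1}\|<M$. Suppose that $\kappa=2M^2L\delta\le\frac14$. For each $\omega\in[-\delta,\delta]^N$, there is a smooth injective map $\Phi:G\to\T^2$ such that
\begin{itemize}
\item[(a)] the orbit $x$ of $z\in G$ and the $\omega$-orbit $y$ of $\Phi(z)$ satisfy $\dist(x_n,y_n)\le2M\delta$ for $0\le n\le N+1$;
\item[(b)] $|\det D\Phi|\ge e^{-N\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
We look for $y=x+\xi$ with $\xi_0=\xi_{N+1}=0$. Set $Q(\xi)_n=f(x_n+\xi_n)-f(x_n)-V_n\xi_n$. Equation~\eqref{eq-noisy} holds for $1\le n\le N$ provided that
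\begin{equation}\label{eq-fix}
\xi=-H(x)^{-1}(\omega+Q(\xi)).
\end{equation}
Now $Q(0)=0$, and $Q$ has Lipschitz constant at most $Lr$ on the ball of radius $r$, since $|f''|\le L$. Take $r=2M\delta$. The right-hand side of~\eqref{eq-fix} has Lipschitz constant at most $\kappa$ on this ball and maps it into its interior. Hence there is a unique solution $\xi$ in the ball, depending smoothly on $z$. Then $\Phi(x_0,x_1)=(x_0,x_1+\xi_1)$ satisfies~(a).

Suppose that $\Phi(z)=\Phi(z')$ and set $\Delta=\xi-\xi'$. Then $x'=x+\Delta$ and $|\Delta|_\infty\le2r$. Subtracting the equations for $\xi$ and $\xi'$ gives $H(x)\Delta=-Q(\Delta)$. Hence $|\Delta|_\infty\le2\kappa|\Delta|_\infty$, so $z=z'$.

Finally, differentiate the identity $y_{N+1}=x_{N+1}$ with respect to $x_1$, keeping $x_0=y_0$ fixed. By~\eqref{eq-det},
\[
\det H(y)\,\det D\Phi=\det H(y)\,\partial y_1/\partial x_1=\det H(x).
\]
Since $\|H(x)^{-1}H(y)-I\|\le MLr=\kappa$, we have $|\det H(y)|\le(1+\kappa)^N|\det H(x)|$. This proves~(b).
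\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\eta\in(0,1]$ be a H\"older exponent for $v$. Take $M=L^2$ and $b=8+1/\eta$. Then $N\kappa\to0$ and $N^{1/2}(M\delta)^\eta\to0$. By Theorem~\ref{thm-inv}, $\mu(G)\to1$.

Let $g:\T^2\to[0,1]$ and $\Psi:C[0,1]\to[0,1]$ be Lipschitz. For $z\in\T^2$, let $\Xi_\omega(z)$ be the value of $g(Z_0)\Psi(\widetilde W)$ on the $\omega$-orbit of $z$. In particular, $\Xi_0=g\,\Psi(W)$. By Lemma~\ref{lem-shadow}(a), $\sup_G|\Xi_\omega\circ\Phi-\Xi_0|\to0$ uniformly in $\omega$. Since $\Phi$ is injective, Lemma~\ref{lem-shadow}(b) gives
\[
\int\Xi_\omega\,d\mu\ge e^{-N\kappa}\int_G\Xi_\omega\circ\Phi\,d\mu\ge\int\Xi_0\,d\mu-o(1).
\]
The same argument applied to $1-\Xi_\omega$ gives the opposite inequality. Averaging over $\omega$ and applying Theorem~\ref{thm-noise}, we obtain
\[
\int g\,\Psi(W)\,d\mu\to\int g\,d\mu\;\E\,\Psi(\sigma B).
\]
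This extends to all integrable $g$ by linearity and approximation, and the result follows.
\end{proof}

\section{Explicit estimates for unstable arcs}
\label{sec-arcs}

In this section the sequence $\omega$ is fixed and arbitrary, and all estimates are uniform in $\omega$. The arcs defined next are a crude version of the standard pairs used in~\cite{BDZ}. We can afford to lose a constant factor at each step, so no control of curvature is needed.

\begin{defn}
An \emph{unstable arc} $\Gamma$ is a curve $t\mapsto(\gamma(t),t)\bmod2\pi$, $t\in I$, where $I\subset\R$ is a compact interval and $\gamma$ is $C^1$ with $|\gamma'|\le\frac12$. Its \emph{length} is $|\Gamma|=|I|$. We denote by $\lambda_\Gamma$ the image on $\T^2$ of normalised Lebesgue measure on $I$. A probability measure is \emph{long} if it is a finite convex combination of measures $\lambda_\Gamma$ with $|\Gamma|=16$.
\end{defn}

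One step of~\eqref{eq-noisy} sends $(y_0,y_1)=(\gamma(t),t)$ to $(t,\tau(t))$, where $\tau=f-\gamma+\omega_1$. If $|V|\ge10$ on an interval $J\subset I$, then
\begin{equation}\label{eq-tau}
\tfrac12|V|\le|\tau'|\le2|V|\quad\text{on $J$},
\end{equation}
and the part of $\Gamma$ over $J$ is mapped onto an unstable arc over $\tau(J)$.

\begin{lemma}\label{lem-upper}
Let $\Gamma$ be an unstable arc with $|\Gamma|\le2\pi$. For all $k\ge1$ and Borel sets $E\subset\T$,
\[
\bigl|\{t\in I:|V(y_j)|\ge10\text{ for }1\le j<k,\ y_k\in E\}\bigr|\le5^{k-1}|E| .
\]
\end{lemma}

\begin{proof}
The case $k=1$ is clear. Up to finitely many points, $I\cap\{|V|\ge10\}$ is a union of at most five intervals on which $|V|$ is monotone. Divide each of them into consecutive pieces $J_1,J_2,\dots$, in order of increasing $|V|$, so that $|\tau(J_i)|=2\pi$ except that the last image may be shorter. By~\eqref{eq-tau}, $\sup_{J_1}|\tau'|^{-1}\le\frac15$. For $i\ge2$,
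\[
2\pi=\int_{J_{i-1}}|\tau'|\le2|J_{i-1}|\inf_{J_i}|V|\le4|J_{i-1}|\inf_{J_i}|\tau'| .
\]
Hence the sum of $\sup|\tau'|^{-1}$ over all the pieces is at most $1+4|I|/2\pi\le5$. The image of each piece is an unstable arc of length at most $2\pi$, so the result follows by induction.
\end{proof}

\begin{lemma}\label{lem-growth}
Let $k=\lceil4b\rceil$. Suppose that $\Gamma$ is an unstable arc with $|\Gamma|\ge L^{-b}$, and that the $\omega$-orbit of some point of $\Gamma$ satisfies $|V(y_j)|\ge L^{1/3}$ for $1\le j\le k$. Then for every $n\ge k+2$, the image of $\lambda_\Gamma$ after $n$ steps is at least $c^n$ times a long measure.
\end{lemma}

\begin{proof}
We use the following consequence of~\eqref{eq-tau}. Suppose that $J\subset I$ is an interval with $|J|\ge\frac14|I|$, $\inf_J|V|\ge10$ and $\sup_J|V|\le C\inf_J|V|$. Then the image of $\lambda_\Gamma$ after one step is at least $c\lambda_{\Gamma'}$, where $\Gamma'$ is the image of the part over $J$, and $|\Gamma'|\ge\frac12|J|\inf_J|V|$.

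As long as the length of the arc is at most $\frac12L^{-2/3}$, the function $V$ varies by at most $\frac12L^{1/3}$ along it. By the assumption on the distinguished point, we can then take $J=I$, and the length is multiplied by at least $\frac14L^{1/3}\ge L^{1/4}$. Hence after at most $k$ steps we reach an arc of length greater than $\frac12L^{-2/3}$.

Next, consider an arc of length $\ell\in[\frac12L^{-2/3},1]$. The zeros of $V$ are more than $3$ apart, and $|V(t)|$ is comparable to $L\dist(t,V^{-1}(0))$. One of the two outer quarters of $I$ is at distance at least $\ell/4$ from $V^{-1}(0)$. Taking this quarter as $J$ gives $|\Gamma'|\ge cL\ell^2$. An arc of length greater than $1$ is first cut into pieces with lengths in $[\frac12,1]$.

After two steps of this second kind, and after every later step, all the arcs retained have length at least $cL^{1/3}\ge16$. If $|\Gamma'|\ge16$, then $\lambda_{\Gamma'}$ is at least half of a long measure.
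\end{proof}

The next result takes the place of statistical stability in~\cite{KKM17}. It is used only to identify the variance.

\begin{lemma}\label{lem-iid}
Fix $n\ge1$ and let $(y_0,y_1)$ have distribution $\mu$. As $L\to\infty$, the vector $(y_0,\dots,y_n)$ converges in distribution to $(U_0,\dots,U_n)$, uniformly in $\omega$.
\end{lemma}

\begin{proof}
Let $\eps\in(0,\frac12)$ and divide $\T$ into $r$ equal intervals. Call such an interval $J$ regular if $\inf_J|\cos|\ge(1-\eps)\sup_J|\cos|$. For all large $r$, at most $\eps r$ of the intervals are not regular.

Let $\Gamma$ be an unstable arc over a regular interval. As $L\to\infty$, we have $\inf|\tau'|/\sup|\tau'|\ge1-\eps-o(1)$, and the length of the image tends to infinity. So for large $L$ and each of the $r$ intervals $J'$, the image of $\lambda_\Gamma$ is at least $(1-2\eps)/r$ times a convex combination of measures $\lambda_{\Gamma'}$ with $\Gamma'$ lying over $J'$.

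Start from arcs with $\gamma\equiv y_0$. It follows that for regular $J_1,\dots,J_n$, the conditional probability given $y_0$ that $y_1\in J_1,\dots,y_n\in J_n$ is at least $(1-2\eps)^nr^{-n}$. These lower bounds have total mass at least $(1-2\eps)^{2n}$. Now let $r\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Martingale approximation for the perturbed family}
\label{sec-noise}

In this section we prove Theorem~\ref{thm-noise}. Constants may depend on $b$. In Subsection~\ref{sec-minor}, we establish a Doeblin condition outside a set of measure $O(L^{-4/3})$. This leads in Subsection~\ref{sec-mart} to a martingale-coboundary decomposition with uniform constants. The proof is completed in Subsection~\ref{sec-pfnoise}.

Let $P\psi(z)=\E(\psi(Z_1)\mid Z_0=z)$, and let $P^*$ be the adjoint of $P$ with respect to $\mu$. The involution $\iota(x,y)=(y,x)$ conjugates each step of~\eqref{eq-noisy} to its inverse. Hence
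\begin{equation}\label{eq-rev}
(P^*\psi)\circ\iota=P(\psi\circ\iota).
\end{equation}

\subsection{A uniform minorisation}\label{sec-minor}

For finite measures $\nu,\nu'$ on $\T^2$ and $r\in(0,1]$, define
\[
\langle\nu,\nu'\rangle_r=r^{-2}(\nu\times\nu')\{(z,z'):\dist(z,\iota z')\le r\},
\]
where $\dist$ is the maximum of the distances in the two coordinates.

\begin{prop}\label{prop-cross}
If $\nu$ and $\nu'$ are long, then $\langle\nu,\nu'\rangle_r\ge2^{-8}$ for all $r\in(0,1]$.
\end{prop}

\begin{proof}
By bilinearity, it suffices to consider two arcs, given by functions $\gamma_i$ on $[t_i-8,t_i+8]$, $i=1,2$. Choose lifts so that $|\gamma_1(t_1)-t_2|\le\pi$ and $|\gamma_2(t_2)-t_1|\le\pi$. The contraction $(t,t')\mapsto(\gamma_2(t'),\gamma_1(t))$ maps the square $|t-t_1|,|t'-t_2|\le2\pi$ into itself. At its fixed point, $(\gamma_1(t),t)=\iota(\gamma_2(t'),t')$. Parameters within $r/2$ of the fixed point give points with $\dist(z,\iota z')\le r$, and such parameters have probability $(r/16)^2$.
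\end{proof}

\begin{lemma}\label{lem-Doeblin}
There exist $n_0\ge1$ and $c_0\in(0,1)$, depending only on $b$, and Borel sets $Y=Y_L\subset\T^2$ with $\mu(\T^2\setminus Y)\le CL^{-4/3}$, such that
\[
P^{2n_0}\psi\ge c_01_Y\int_{\iota Y}\psi\,d\mu\quad\text{a.e.}
\]
for all bounded measurable $\psi\ge0$.
\end{lemma}

\begin{proof}
Let $k=\lceil4b\rceil$ and $n_0=2k+3$. Let $F_i$ be the event that $|V(y_j)|\ge L^{1/3}$ for $i+1\le j\le i+k$. Define $Y$ to be the set of $z$ such that $F_1\cup F_{k+1}$ has probability at least $\frac12$ given $Z_0=z$.

Set $E=\{|V|<L^{1/3}\}$. If $F_1$ and $F_{k+1}$ both fail, then there are times $2\le i<j\le2k+1$ with $y_i,y_j\in E$ and no visit to $E$ in between. Given $\omega$, the pair $(y_i,y_{i+1})$ has distribution $\mu$. Conditioning also on $y_i$ and applying Lemma~\ref{lem-upper}, we see that this event has probability at most $C|E|^2$. By~\eqref{eq-strip} and Markov's inequality, $\mu(\T^2\setminus Y)\le CL^{-4/3}$.

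Let $\nu_z$ be the law of $Z_{n_0}$ given $Z_0=z$. If $z\in Y$, then there exists $i\in\{1,k+1\}$ such that $F_i$ has conditional probability at least $\frac14$. Freeze all the noise variables except $\omega_i$. Then $Z_i$ has law $\lambda_\Gamma$, where $\Gamma$ is an unstable arc of length $2\delta$ with $\gamma\equiv y_i$. With probability at least $\frac14$, the frozen variables are such that $F_i$ holds for some value of $\omega_i$. In that case, by Lemma~\ref{lem-growth}, the conditional law of $Z_{n_0}$ is at least $c$ times a long measure. Applying Proposition~\ref{prop-cross} and integrating over the frozen variables, we obtain
\[
\langle\nu_z,\nu_{z'}\rangle_r\ge c\quad\text{for all $z,z'\in Y$, $r\in(0,1]$}.
\]

Now integrate over $z\in Y_1$ and $z'\in Y_2$, where $Y_1,Y_2\subset Y$ are Borel. The measure $\int_{Y_j}\nu_z\,d\mu(z)$ has bounded density $u_j=(P^*)^{n_0}1_{Y_j}$. Letting $r\to0$ gives
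\[
\int u_1\,(u_2\circ\iota)\,d\mu\ge c_0\,\mu(Y_1)\mu(Y_2).
\]
By~\eqref{eq-rev}, the left-hand side equals $\int_{Y_1}P^{2n_0}1_{\iota Y_2}\,d\mu$. Since $Y_1$ and $Y_2$ are arbitrary, the result follows.
\end{proof}

\begin{cor}\label{cor-mix}
There exists $\theta\in(0,1)$, depending only on $b$, such that
\[
|P^n\psi|_1\le C(\theta^n+L^{-4/3})|\psi|_\infty
\]
for all $n\ge0$ and all bounded measurable $\psi$ with $\int\psi\,d\mu=0$.
\end{cor}

\begin{proof}
Suppose that $|\psi|_\infty\le1$, and let $\beta=\mu(\T^2\setminus Y)\le\frac12$. By Lemma~\ref{lem-Doeblin}, the operator $\widetilde P\psi=P^{2n_0}\psi-c_01_Y\int_{\iota Y}\psi\,d\mu$ is positive. Hence
\[
|\widetilde P\psi|_1\le\int\widetilde P|\psi|\,d\mu=|\psi|_1-c_0\mu(Y)\int_{\iota Y}|\psi|\,d\mu\le|\psi|_1-\tfrac12c_0(|\psi|_1-\beta).
\]
Also $|\int_{\iota Y}\psi\,d\mu|\le\beta$, since $\psi$ has mean zero. Therefore
\[
|P^{2n_0}\psi|_1\le(1-\tfrac12c_0)|\psi|_1+2c_0\beta .
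\]
The function $P^{2n_0}\psi$ again has mean zero and is bounded by $1$. Iterating, $|P^{2jn_0}\psi|_1\le(1-\frac12c_0)^j+4\beta$. Finally, $|P^n\psi|_1$ is nonincreasing in $n$.
\end{proof}

\subsection{Martingale-coboundary decomposition}\label{sec-mart}

The following is the counterpart of the decomposition in~\cite[Section~4]{KKM17}. The series defining $\chi$ has to be truncated, which produces the remainder $e$. Let $q=[\log^2L]$ and set
\[
\chi=\sum_{j=0}^{q-1}P^jv,\qquad e=P^qv,\qquad m_n=\chi(Z_{n+1})-(P\chi)(Z_n).
\]
Then $m_n$ is a stationary sequence of martingale differences. Since $\chi-P\chi=v-e$,
\begin{equation}\label{eq-decomp}
v(Z_n)=m_n+\chi(Z_n)-\chi(Z_{n+1})+e(Z_n).
\end{equation}

\begin{prop}\label{prop-mart}
We have $|\chi|_4+|m_0|_4\le C|v|_\infty$ and $|e|_1\le CL^{-4/3}|v|_\infty$. Moreover, $\E\,m_0^2\to\sigma^2$ as $L\to\infty$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor-mix} and the bound $|P^jv|_\infty\le|v|_\infty$,
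\[
|P^jv|_4\le C(\theta^{j/4}+L^{-1/3})|v|_\infty .
\]
Summing over $j<q$ gives the estimate for $\chi$, and hence for $m_0$. The estimate for $e$ is Corollary~\ref{cor-mix} with $n=q$. Since $|e|_2\to0$,
\begin{align*}
\E\,m_0^2=|\chi|_2^2-|P\chi|_2^2&=\int(v-e)(2\chi-v+e)\,d\mu\\
&=\int v^2\,d\mu+2\sum_{j=1}^{q-1}\int v\,P^jv\,d\mu+o(1).
\end{align*}
By Lemma~\ref{lem-iid}, the $j$th term in the sum converges to $\E\,v(U_0,U_1)v(U_j,U_{j+1})$, which vanishes for $j\ge2$. By Corollary~\ref{cor-mix}, the terms with $j\ge j_0$ contribute $O(\theta^{j_0}+qL^{-4/3})$. Let $L\to\infty$ and then $j_0\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-noise}}\label{sec-pfnoise}

By Proposition~\ref{prop-mart} and~\eqref{eq-range},
\[
N^{-1/2}\Bigl|\max_{n\le N}|\chi(Z_n)|\Bigr|_4=O(N^{-1/4}),\qquad
N^{-1/2}\sum_{n<N}\E|e(Z_n)|=O(L^{-1/3}).
\]
So only the martingale part of~\eqref{eq-decomp} contributes to the limit of $\widetilde W$.

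The conditional variance of $m_n$ is $w(Z_n)$, where $w=P(\chi^2)-(P\chi)^2\ge0$. We have $|w|_2=O(1)$ and $\int w\,d\mu\to\sigma^2$. Let $w_K=\min\{w,K\}$, so $|w-w_K|_1=O(1/K)$. By Corollary~\ref{cor-mix}, for $t\in[0,1]$ the variance of $N^{-1}\sum_{n<Nt}w_K(Z_n)$ is at most $CK^2(N^{-1}+L^{-4/3})$. Since $K$ is arbitrary,
\[
N^{-1}\sum_{n<Nt}w(Z_n)\to\sigma^2t\quad\text{in probability}.
\]
Also, the bound on $|m_0|_4$ gives the Lindeberg condition $\E\bigl(m_0^21_{\{|m_0|>\eps\sqrt N\}}\bigr)\to0$ for every $\eps>0$. These are the two hypotheses of the invariance principle for martingale difference arrays~\cite[Theorem~18.2]{Billingsley}. Hence $\widetilde W\to\sigma B$ in distribution. (If $\sigma=0$, use Doob's inequality instead.)

It remains to include $g$. Let $\widetilde W^{(j)}$ be the process built from $Z_j,Z_{j+1},\dots$. Then $\sup_t|\widetilde W^{(j)}(t)-\widetilde W(t)|\le2j|v|_\infty N^{-1/2}$. Set $h(z)=\E(\Psi(\widetilde W)\mid Z_0=z)$. By the Markov property and Corollary~\ref{cor-mix},
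\[
\E\,g(Z_0)\Psi(\widetilde W^{(j)})=\int g\,P^jh\,d\mu=\int g\,d\mu\;\E\,\Psi(\widetilde W)+O(\theta^j+L^{-4/3}).
\]
Let $L,N\to\infty$ and then $j\to\infty$. \qed

\section{Invertibility of the Jacobi matrix}
\label{sec-inv}

In this section we prove Theorem~\ref{thm-inv}, so there is no noise. As in Ma\~n\'e's work on quasi-Anosov diffeomorphisms~\cite{Mane}, we detect the failure of hyperbolicity through bounded solutions of the linearised equation.

Let $m=[\log L]$. Define $D\subset\T^2$ to be the closed set of orbits for which there exist $\psi_{-m},\dots,\psi_m\in[-1,1]$ with
\begin{equation}\label{eq-D}
\psi_0=1,\qquad|V_j\psi_j-\psi_{j-1}-\psi_{j+1}|\le L^{-2}\quad\text{for $|j|<m$}.
\end{equation}
The set $D$ is invariant under time reversal, and $|V_0|\le3$ on $D$. We show that $D$ has measure $o(L^{-2})$ once long stays near the critical strips are removed. Subsection~\ref{sec-single} deals with the part of $D$ where $|V_1|$ and $|V_{-1}|$ are both large, and Subsection~\ref{sec-double} with the rest. The estimates are combined in Subsection~\ref{sec-pfinv}.

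\subsection{Isolated critical times}\label{sec-single}

We first construct a globally defined approximation to the slope of the stable direction. Fix a $C^1$ function $\rho:\R\to[0,1]$ with $\rho=0$ on $[-50,50]$, $\rho=1$ outside $(-100,100)$ and $|\rho'|\le\frac1{25}$. Define $s^{(i)}:\T^2\to\R$ by $s^{(0)}=0$ and
\begin{equation}\label{eq-s}
s^{(i+1)}(x,y)=\frac{\rho(V(y))}{V(y)-s^{(i)}(T(x,y))},
\end{equation}
where the right-hand side is zero if $|V(y)|\le50$.

\begin{prop}\label{prop-s}
Each $s^{(i)}$ is $C^1$, with $|s^{(i)}|\le\frac1{49}$ and $|\partial_xs^{(i)}|,|\partial_ys^{(i)}|\le L/20$.
\end{prop}

\begin{proof}
We argue by induction. It suffices to consider points with $|V|=|V(y)|\ge50$, where the denominator in~\eqref{eq-s} has modulus at least $|V|-1\ge49$. The derivatives of $s^{(i)}\circ T$ with respect to $x$ and $y$ are both bounded by $(1+|V|)L/20$. Since $|V'|\le L$, both derivatives of $s^{(i+1)}$ are bounded by
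\[
\frac{L}{25(|V|-1)}+\frac{L+(1+|V|)L/20}{(|V|-1)^2}\le\frac L{20}. \qedhere
\]
\end{proof}

Define
\[
\Theta(x_0,x_1)=V_0-s^{(m)}(x_0,x_1)-s^{(m)}(x_0,x_{-1}),
\]
and let $S_\eta=\{|V_0|\le3,\ |\Theta|\le\eta\}$. Both are invariant under time reversal.

\begin{prop}\label{prop-Theta}
For all $\eta\in(0,1]$ and $k\ge1$, we have $\mu(S_\eta)\le C\eta L^{-1}$ and
\[
\mu\bigl(S_\eta\cap\{|V_j|\ge100\text{ for }1\le j<k,\ |V_k|<100\}\bigr)\le C5^k\eta L^{-2}.
\]
\end{prop}

\begin{proof}
The set $\{|V_0|\le3\}$ consists of two strips, on which $|V'(x_0)|\ge\frac9{10}L$. Recall that $x_{-1}=f(x_0)-x_1$. By Proposition~\ref{prop-s}, on these strips
\[
|\partial\Theta/\partial x_0|\ge\tfrac9{10}L-(2+|V_0|)\tfrac1{20}L\ge\tfrac12L,\qquad|\partial\Theta/\partial x_1|\le\tfrac1{10}L .
\]
Also $|\Theta-V_0|<1$. Hence for $|u|\le1$, the level set $\{\Theta=u\}$ in each strip is a graph $x_0=\gamma_u(x_1)$ over the whole circle, with $|\gamma_u'|\le\frac15$. In particular, it is an unstable arc of length $2\pi$.

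In the coordinates $(u,x_1)$, the measure $\mu$ has density at most $C/L$. This gives the first estimate. The second follows by applying Lemma~\ref{lem-upper} to each level set, with $E=\{|V|<100\}$, and using~\eqref{eq-strip}.
\end{proof}

\begin{lemma}\label{lem-single}
There is an absolute constant $C$ such that for every $K\ge100$,
\[
\limsup_{L\to\infty}L^2\mu\bigl(D\cap\{|V_1|>K,\ |V_{-1}|>K\}\bigr)\le C/K .
\]
\end{lemma}

\begin{proof}
Consider an orbit in this set, with $\psi$ as in~\eqref{eq-D}. Let $k$ be the least integer in $[2,m)$ such that $|V_k|<100$ or $|V_{-k}|<100$. If there is no such integer, let $k=m$.

For $1\le j\le m$, set $s_j=s^{(m+1-j)}(x_{j-1},x_j)$ and $d_j=\psi_j-s_j\psi_{j-1}$. Then $|d_j|\le2$. For $1\le j<k$, we have $s_j=1/(V_j-s_{j+1})$, and so
\[
(V_j-s_{j+1})d_j=d_{j+1}+(V_j\psi_j-\psi_{j-1}-\psi_{j+1}).
\]
Hence $|d_j|\le(|d_{j+1}|+L^{-2})/(|V_j|-1)$. Iterating,
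\[
|\psi_1-s^{(m)}(x_0,x_1)|=|d_1|\le2(K-1)^{-1}99^{2-k}+L^{-2}.
\]
The same bound holds for $|\psi_{-1}-s^{(m)}(x_0,x_{-1})|$. By~\eqref{eq-D} with $j=0$, the orbit lies in $S_{\eta_k}$, where
\[
\eta_k=4(K-1)^{-1}99^{2-k}+3L^{-2}\le1 .
\]
By Proposition~\ref{prop-Theta} and time reversal, the measure to be estimated is at most
\[
CL^{-2}\sum_{k=2}^{m-1}5^k\eta_k+CL^{-1}\eta_m\le CL^{-2}\bigl(K^{-1}+5^mL^{-2}+L^{-1}\bigr).
\]
Finally, $5^m\le L^{\log5}=o(L^2)$.
\end{proof}

\subsection{Consecutive critical times}\label{sec-double}

Near the critical strips, the standard map is approximated by conservative H\'enon maps. This rescaling is well known from the study of accelerator modes~\cite{Karney,MSV}. Let $j_L$ be an integer nearest to $L/\pi$, and write
\[
L=\pi j_L+a_L/L,\qquad|a_L/L|\le\pi/2 .
\]
For $\vs=\pm1$ and bounded $X$, Taylor expansion at $x=\vs\pi/2+X/L$ gives
\begin{equation}\label{eq-Taylor}
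\begin{aligned}
f(x)&=\pi(1+j_L)+L^{-1}\bigl(2X+\vs(a_L-\tfrac12X^2)\bigr)+O(L^{-3})\bmod2\pi,\\
V(x)&=2-\vs X+O(L^{-2}).
\end{aligned}
\end{equation}

It suffices to prove Theorem~\ref{thm-inv} along some subsequence of any given sequence. We may therefore assume from now on that $j_L$ has constant parity and that $a_L\to a\in[-\infty,\infty]$. Set $R=16+|a|$ if $a$ is finite, and $R=16$ otherwise. For $\ell\ge1$, define
\[
\Lambda_\ell=\{|V_j|\le R+3\text{ for }0\le j\le\ell\}\cup\{|V_j|\le R+3\text{ for }-\ell\le j\le0\}.
\]

\begin{lemma}\label{lem-double}
For every fixed $K$ and $\ell$,
\[
L^2\mu\bigl((D\setminus\Lambda_\ell)\cap\{|V_1|\le K\text{ or }|V_{-1}|\le K\}\bigr)\to0 .
\]
\end{lemma}

\begin{proof}
By time reversal, it suffices to consider the set $D'=(D\setminus\Lambda_\ell)\cap\{|V_1|\le K\}$. Its points have the form
\[
x_0=\vs_0\pi/2+X_0/L,\qquad x_1=\vs_1\pi/2+X_1/L,
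\]
with $\vs_0,\vs_1=\pm1$, $|X_0|\le6$ and $|X_1|\le K+3$. Here $dx_0\,dx_1=L^{-2}dX_0\,dX_1$. Fix the two signs. By the bounded convergence theorem, it is enough to show that almost every $(X_0,X_1)$ corresponds to a point of $D'$ for only finitely many $L$ in the sequence.

Suppose that $(X_0,X_1)$ corresponds to a point of $D'$ for infinitely many $L$. Along a subsequence of these, the sequences in~\eqref{eq-D} converge pointwise to a sequence $\psi:\Z\to[-1,1]$ with $\psi_0=1$.

\vspace{1ex}\noindent\emph{Case 1: $|a|=\infty$.}
By~\eqref{eq-Taylor}, $x_2=\pi/2+\vs_1a_L/L+O(1/L)\bmod\pi$. Since $|a_L/L|\le\pi/2$, we obtain $|V_2|\ge\frac2\pi|a_L|-O(1)\to\infty$. Similarly $|V_{-1}|\to\infty$. By~\eqref{eq-D}, $\psi_2=\psi_{-1}=0$. The limiting equations at $j=0$ and $j=1$ now give
\[
(2-\vs_0X_0)(2-\vs_1X_1)=1,
\]
which defines a null set.

\vspace{1ex}\noindent\emph{Case 2: $a$ is finite.}
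Define signs $\vs_n$, $n\in\Z$, by $\vs_{n+1}=(-1)^{j_L}\vs_{n-1}$. Define $X_n$, $n\in\Z$, by
\begin{equation}\label{eq-Henon}
X_{n+1}+X_{n-1}=2X_n+\vs_n(a-\tfrac12X_n^2).
\end{equation}
By~\eqref{eq-Taylor} and induction, for each fixed $n\in\Z$ we have $x_n=\vs_n\pi/2+(X_n+o(1))/L$ and $V_n\to2-\vs_nX_n$. Hence $\psi$ is a nonzero bounded solution of the linearised equation
\begin{equation}\label{eq-var}
\psi_{n+1}+\psi_{n-1}=(2-\vs_nX_n)\psi_n,\qquad n\in\Z .
\end{equation}
Since the orbits lie outside $\Lambda_\ell$, we have $|X_n|\ge R$ for some $n>0$ and for some $n<0$, whereas $|X_0|<R$. Apply Lemma~\ref{lem-Henon}(a) at the first such time in each direction. This shows that $|X_n|\to\infty$ as $n\to\pm\infty$. By Lemma~\ref{lem-Henon}(b), the point $(X_0,X_1)$ lies in a null set.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-inv}}\label{sec-pfinv}

Suppose that $\|H^{-1}\|\ge L^2$. Then there exist $\psi\in\R^N$ and $n\in[1,N]$ such that $\psi_n=|\psi|_\infty=1$ and $|H\psi|_\infty\le L^{-2}$. In particular, $|V_n|\le3$. By~\eqref{eq-strip}, the probability that $|V_n|\le3$ for some $n$ within distance $m$ of $1$ or $N$ is $O(m/L)$. For all other $n$, we have $(x_n,x_{n+1})\in D$. Hence for every $\ell\ge1$,
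\begin{equation}\label{eq-union}
\mu(\|H^{-1}\|\ge L^2)\le O(m/L)+N\mu(D\setminus\Lambda_\ell)+\mu\Bigl(\bigcup_{n=1}^NT^{-n}\Lambda_\ell\Bigr).
\end{equation}
By Lemmas~\ref{lem-single} and~\ref{lem-double}, $\limsup N\mu(D\setminus\Lambda_\ell)\le CA/K$ for every $K\ge100$. So the second term tends to zero.

If $(x_n,x_{n+1})\in\Lambda_\ell$, then $|V_j|\le R+3$ at $\ell+1$ consecutive times. One of the first $\ell$ of these times is a multiple of $\ell$. So on the last event in~\eqref{eq-union}, there is a multiple $j$ of $\ell$ in $[-\ell,N+\ell]$ with $|V_j|,|V_{j+1}|\le R+3$. Since $x_j$ and $x_{j+1}$ are independent and uniform, this has probability at most $C(N/\ell+3)R^2L^{-2}$. Therefore
\[
\limsup\mu(\|H^{-1}\|\ge L^2)\le CAR^2/\ell .
\]
The constant $R$ does not depend on $\ell$, so the result follows on letting $\ell\to\infty$. \qed

\section{Examples: Diffusion and growth of derivatives}
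\label{sec-eg}

\begin{eg}[Diffusion of momentum]
Let $(x_0,p_0)$ have a fixed absolutely continuous distribution on the cylinder. Then $(x_{-1},x_0)=(x_0-p_0,x_0)$ has a fixed absolutely continuous distribution on $\T^2$, and $p_n-p_0=L\sum_{j=0}^{n-1}\sin x_j$. Apply Theorem~\ref{thm-main} with $v(x,y)=\sin y$. Under condition~\eqref{eq-range}, the process $(p_{[Nt]}-p_0)/(L\sqrt N)$ converges in distribution to $B/\sqrt2$, as predicted by the random phase approximation.
\end{eg}

Our main application is to the slow-fast system~\eqref{eq-slowfast}.

\begin{cor}\label{cor-slowfast}
Let $\alpha\ge1$, and let $(\varphi_0,\zeta_0)$ have a fixed absolutely continuous distribution on $(\R/\Z)\times\R$. As $\eps\to0$, the process $t\mapsto\zeta_{[t/\eps^2]}-\zeta_0$ converges in distribution to $B/\sqrt2$ on every bounded time interval.
\end{cor}

\begin{proof}
Let $h=\eps^{1+\alpha}$ and $\varphi_{-1}=\varphi_0-\zeta_0/h\bmod1$. Then $x_n=2\pi\varphi_n$ satisfies~\eqref{eq-rec} with $L=2\pi\eps^{-\alpha}$, and $\zeta_n-\zeta_0=\eps\sum_{j=0}^{n-1}\sin x_j$. Since $\alpha\ge1$, we have $\eps^{-2}\le L^2$.

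Let $g$ be the density of $(\varphi_0,\zeta_0)$. The pair $(\varphi_0,\zeta_0/h\bmod1)$ has density
\[
(\varphi,u)\mapsto h\sum_{k\in\Z}g(\varphi,h(u+k)).
\]
This converges to $\int g(\varphi,\zeta)\,d\zeta$ uniformly if $g$ is continuous with compact support, and hence in mean for general $g$. So the law of $(x_{-1},x_0)$ converges in total variation to a fixed absolutely continuous measure. Now apply Theorem~\ref{thm-main} and Remark~\ref{rmk-time} with $v(x,y)=\sin y$.
\end{proof}

As a by-product, Chirikov's value $\log(L/2)$ for the Lyapunov exponent~\cite{Chirikov} is correct on the same time scales.

\begin{cor}
Under condition~\eqref{eq-range}, $N^{-1}\log\|DT_L^N\|-\log(L/2)\to0$ in probability with respect to $\mu$.
\end{cor}

\begin{proof}
By~\eqref{eq-det}, $|\det H|\le\|DT^N\|\le\prod_{n=1}^N(|V_n|+1)$. By Weyl's inequality, the eigenvalues $\lambda_n$ of $H$ can be labelled so that $|\lambda_n-V_n|\le2$. By Theorem~\ref{thm-inv}, we may restrict to orbits with $|\lambda_n|\ge L^{-2}$ for all $n$.

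If $|\cos x_n|\ge L^{-1/2}$, then $\log|\lambda_n|$ and $\log(|V_n|+1)$ are both equal to $\log L+\log|\cos x_n|+O(L^{-1/2})$. At the remaining times both are $O(\log L)$. These times contribute $O(L^{-1/2}\log L)$ in mean to each of the averages involved. Hence
\[
N^{-1}\log\|DT^N\|-\log L-N^{-1}\sum_{n=1}^N\log|\cos x_n|\to0
\]
in probability. Approximate $\log|\cos x|$ in mean by H\"older functions, and use Theorem~\ref{thm-main} and the invariance of $\mu$. It follows that the last average converges in probability to $\frac1{2\pi}\int_\T\log|\cos x|\,dx=-\log2$.
\end{proof}

\appendix

\section{Tangencies along escaping orbits of H\'enon maps}
\label{sec-Henon}

This appendix contains the result used in Lemma~\ref{lem-double}. The functions $G^\pm$ below are the escape rate functions of Hubbard \& Oberste-Vorth~\cite{HO}. The set where their level curves are tangent is a real form of the critical locus studied by Bedford \& Smillie~\cite{BS}. We give a direct proof of the facts that are needed.

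\begin{lemma}\label{lem-Henon}
Fix $a\in\R$ and signs $\vs_n$, $n\in\Z$, and let $R=16+|a|$. Consider solutions of~\eqref{eq-Henon}.
\begin{itemize}
\item[(a)] If
\begin{equation}\label{eq-escape}
|X_n|\ge\max\{R,|X_{n-1}|\},
\end{equation}
then $|X_{j+1}|\ge\frac14|X_j|^2\ge4|X_j|$ for all $j\ge n$. The analogous statement holds in backward time.
\item[(b)] The set of $(X_0,X_1)\in\R^2$ for which $|X_n|\to\infty$ as $n\to\pm\infty$ and~\eqref{eq-var} has a nonzero bounded solution has Lebesgue measure zero.
\end{itemize}
\end{lemma}

\begin{proof}
Under condition~\eqref{eq-escape},
\begin{equation}\label{eq-quad}
|X_{n+1}+\tfrac12\vs_nX_n^2|\le3|X_n|+|a|\le4|X_n|\le\tfrac14|X_n|^2 .
\end{equation}
Part~(a) follows by induction, and is valid also for complex solutions. We prove part~(b) in three steps.

\vspace{1ex}\noindent\emph{Escape rates.}
Let $U^+\subset\R^2$ be the set where~\eqref{eq-escape} holds for some $n\ge1$. By part~(a), the inequality is strict at all later times, so $U^+$ is open. Outside $U^+$ the forward orbit is bounded.

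Let $M_n=\max\{R,|X_{n-1}|,|X_n|\}$. Then $M_{n+1}\le M_n^2$, so $2^{-n}\log M_n$ decreases to an upper semicontinuous function $G^+\ge0$, which vanishes outside $U^+$. If~\eqref{eq-escape} holds, then by part~(a)
\begin{equation}\label{eq-G}
G^+\ge2^{-n}\log(|X_n|/4)>0 .
\end{equation}
Each point of $U^+$ has a complex neighbourhood on which~\eqref{eq-escape} holds for all large $n$. There, by~\eqref{eq-quad}, the pluriharmonic functions $2^{-n}\log|X_n|$ converge uniformly. Hence $G^+$ is real analytic on $U^+$, with
\begin{equation}\label{eq-dG}
dG^+=\lim_{n\to\infty}2^{-n}\,dX_n/X_n .
\end{equation}
Being nonnegative and upper semicontinuous, $G^+$ is also continuous at its zeros. So it is continuous on $\R^2$.

Define $U^-$ and $G^-$ in the same way in backward time. If $(X_0,X_1)$ is large, then either~\eqref{eq-escape} holds with $n=1$ or its backward version holds with $n=0$. By~\eqref{eq-G}, $\max\{G^+,G^-\}\to\infty$ as $(X_0,X_1)\to\infty$.

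\vspace{1ex}\noindent\emph{Transversality.}
We claim that $dG^+\wedge dX_{n-1}\ne0$ wherever~\eqref{eq-escape} holds. Tangent vectors correspond to solutions $\psi_j=dX_j$ of~\eqref{eq-var}. Take the solution with $\psi_{n-1}=0$ and $\psi_n=1$. By induction, $|\psi_j|$ is increasing and $|\psi_{j+1}/\psi_j+\vs_jX_j|\le3$ for $j\ge n$. Together with~\eqref{eq-quad}, this shows that the numbers $r_j=2^{-j}\psi_j/X_j$ are nonzero and satisfy
\[
r_{j+1}/r_j=1+O(|X_j|^{-1}).
\]
The errors are summable, so $\lim r_j\ne0$. By~\eqref{eq-dG}, $dG^+$ does not vanish on the kernel of $dX_{n-1}$. This proves the claim.

\vspace{1ex}\noindent\emph{Conclusion.}
By~\eqref{eq-dG} and its backward version, a bounded solution of~\eqref{eq-var} is annihilated by both $dG^+$ and $dG^-$. So the set in part~(b) is contained in the zero set of the real analytic form $dG^+\wedge dG^-$ on $U^+\cap U^-$. Suppose that this zero set has positive measure. Then the form vanishes identically on a connected component $\Omega$ of $U^+\cap U^-$. Choose $z_0\in\Omega$ and let
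\[
\Sigma=\{z\in\Omega:G^+(z)=G^+(z_0),\ G^-(z)=G^-(z_0)\}.
\]
The full joint level set is a compact subset of $U^+\cap U^-$, and $\Omega$ is closed in $U^+\cap U^-$. Hence $\Sigma$ is compact, and~\eqref{eq-escape} holds on all of $\Sigma$ for a single $n$.

On $\Omega$ we have $dG^+\ne0$ and $dG^+\wedge dG^-=0$. So $G^-$ is locally constant along the level curves of $G^+$, and $\Sigma$ contains a neighbourhood of each of its points in the corresponding level curve. At a point where $X_{n-1}$ attains its maximum on $\Sigma$, it follows that $dG^+\wedge dX_{n-1}=0$. This contradicts the claim.
\end{proof}

\end{document}
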